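\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{setting}[definition]{Setting}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}

\title[Virtual embeddings between mapping class groups]{On virtual embeddings between mapping class groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every injective homomorphism from a finite index subgroup of the mapping class group of a closed surface of genus at least three to the mapping class group of an orientable surface of finite type is virtually induced by a finite covering. If the source has punctures or boundary, the same holds on an invariant subsurface of the target, up to filling in punctures. We also extend Katayama--Kuno's criterion for virtual embeddings of braid groups to all sources of genus zero and to all compact sources, except when the source has genus one and the target has genus zero.
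\end{abstract}

\maketitle

\section{Introduction}

We denote by $S_{g,p}^{b}$ the connected oriented surface which has genus $g$, $p$ punctures and $b$ boundary circles, and we omit $p$ or $b$ when it is zero.
All surfaces in our statements have negative Euler characteristic.
The {\it mapping class group} $\Mod(S)$ consists of the isotopy classes of orientation-preserving homeomorphisms of $S$ that are the identity on $\partial S$, and $\PMod(S)$ is the subgroup fixing every puncture.
A {\it virtual embedding} of a group $H$ into a group $G$ is a monomorphism to $G$ whose domain has finite index in $H$.
Katayama--Kuno \cite{KK} found all surfaces whose mapping class groups admit a virtual embedding of the braid group $B_n=\Mod(S_{0,n}^{1})$.
Here we replace the punctured disk by other surfaces.
The target is always $F=S_{h,q}^{r}$.

\begin{theorem}\label{main_1}
Suppose $g\geq 3$.
Then $\Mod(S_g)$ is virtually embedded in $\Mod(F)$ if and only if $q=r=0$ and $g-1$ divides $h-1$.
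\end{theorem}

\begin{theorem}\label{main_2}
Suppose $b\geq 1$ and $(g,h)\neq(1,0)$.
Then $\Mod(S_g^b)$ is virtually embedded in $\Mod(F)$ if and only if
$$g\leq h \quad\mbox{and}\quad 3g+2b\leq 3h+q+2r.$$
\end{theorem}

\begin{theorem}\label{main_3}
Suppose $n=p+b\geq 4$.
Then $\Mod(S_{0,p}^b)$ is virtually embedded in $\Mod(F)$ if and only if one of the following holds:
\begin{enumerate}
\item[(1)] $n\leq 2h+q+r$ and $p+2b\leq 3h+q+2r$,
\item[(2)] $1\leq q+r\leq 2$, $n=2h+q+r+1$ and $b\leq r$,
\item[(3)] $q=r=0$ and $p+2b\leq 2h+2$.
\end{enumerate}
\end{theorem}

For $b=1$, Theorem \ref{main_3} is the criterion of \cite[Theorems 1.1 and 1.2]{KK}, and we deduce the general case from the results of that paper on right-angled Artin groups.
The groups $\Mod(S_2)$, $\Mod(S_1^1)$ and $\Mod(S_1^2)$ are abstractly commensurable with $\Mod(S_{0,6})$, $\Mod(S_{0,3}^1)$ and $\Mod(S_{0,3}^2)$, so Theorem \ref{main_3} covers them too.

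Theorem \ref{main_1} comes from our principal result, which describes the virtual embeddings themselves.
It places no bound on the index or on the target.
Write $S^\circ$ for the interior of $S$.
A {\it piece} of $F$ is a component of the complement of a possibly empty multicurve in $F^\circ$, regarded as a punctured surface.

\begin{theorem}\label{main_4}
Suppose $g\geq 3$, and let $\phi$ be a virtual embedding of $\Mod(S)$ into $\Mod(F)$, where $S=S_{g,p}^b$.
Then there are a piece $W$ of $F$ and an identification of $W$ with a finite cover of $S^\circ$, possibly with some punctures filled in, such that for every $f$ in some finite index subgroup, $\phi(f)$ preserves $W$ and acts on $W$ as a lift of $f$.

In particular, if $S$ is closed, then $F$ is an unbranched cover of $S$, and $\phi$ is given on a finite index subgroup by lifting homeomorphisms.
\end{theorem}

\begin{corollary}\label{main_cor}
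Suppose $g\geq 3$ and $h\leq 2g-2$.
Then $\Mod(S_{g,p})$ is virtually embedded in $\Mod(F)$ if and only if $F\cong S_{g,p}$.
\end{corollary}

The assumption $g\geq 3$ is optimal, because $\Mod(S_2)$ is virtually embedded in $\Mod(S_{0,6})$.
The bound $2g-2$ is also optimal, because a double cover of $S_g$ has genus $2g-1$.

A conjecture attributed to Mirzakhani predicts that, in high genus, a homomorphism between finite index subgroups of mapping class groups either has finite image or comes from a manipulation of surfaces; see the survey \cite{AS16}.
Theorem \ref{main_4} confirms this for injective homomorphisms with closed source.
Examples arising from coverings and inclusions are due to Birman--Hilden \cite{BH}, Paris--Rolfsen \cite{PR} and Aramayona--Leininger--Souto \cite{ALS}.
Homomorphisms defined on the entire pure mapping class group were classified by Aramayona--Souto \cite{AS12} for $g\geq 6$ and $h\leq 2g-2$, and by De Pool \cite{DP} for $g\geq 4$ and $h\leq 6\cdot 2^{g-4}$.
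Their proofs use torsion and braid relations, which are lost in finite index subgroups.
For such subgroups, Shackleton \cite{Sh} proved rigidity when the complexity of the target does not exceed that of the source, and Katayama--Kuno \cite{KK18} obtained necessary inequalities.
Chen--Salter \cite{CS} showed that the Birman exact sequence does not virtually split for $g\geq 4$.
Theorem \ref{main_1} contains this statement and extends it to $g=3$.

\begin{remark}
Among compact sources, we leave open only $S_1^b$ with $b\geq 3$ and $h=0$.
For punctured sources of positive genus we give no numerical criterion beyond Corollary \ref{main_cor}.
Theorem \ref{main_4} does not describe the action outside $W$.
\end{remark}

The sections are arranged as follows.
Section \ref{const} supplies the embeddings needed for the ``if parts".
In Section \ref{holo}, we reduce Theorem \ref{main_4} to the irreducible case and realize $\phi$ by a holomorphic map, using a theorem of Daskalopoulos--Mese \cite{DM}.
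In Section \ref{tetra}, we cut the source along the pattern of a tetrahedron and find a copy of its homology in the homology of the target.
In Section \ref{cover}, this copy is turned into a covering map.
The last section completes the proofs.

\section{Constructions of virtual embeddings \label{const}}

Curves are simple, essential and non-peripheral, and are taken up to isotopy.
For $S=S_{g,p}^b$, put $\xi(S)=3g-3+p+b$ and $\rk(S)=\xi(S)+b$.
By \cite{BLM}, $\rk(S)$ is the maximal rank of a free abelian subgroup of $\Mod(S)$.
The first construction is classical; compare \cite{ALS, BH}.

\begin{proposition}\label{lift}
If $F$ is a finite cover of $S_g$, then $\Mod(S_g)$ is virtually embedded in $\Mod(F)$.
\end{proposition}
\begin{proof}
Let $A$ be the stabilizer of $H=\pi_1(F)$ in $\mathrm{Aut}^+(\pi_1(S_g))$.
Roots are unique in $\pi_1(S_g)$, so $A/H$ injects into $\Mod(F)$.
The map $A/H\to\Mod(S_g)$ has finite kernel and its image has finite index.
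Restrict it to a torsion-free subgroup of finite index.
\end{proof}

\begin{proposition}\label{glue}
If $b\geq 1$, $g\leq h$ and $3g+2b\leq 3h+q+2r$, then $\Mod(S_g^b)\hookrightarrow\Mod(F)$.
\end{proposition}
\begin{proof}
By \cite{PR}, gluing on surfaces of negative Euler characteristic induces an injection of mapping class groups.
Gluing a pair of pants to one circle increases $b$ by one, so we may assume $b=r+\lfloor(3(h-g)+q)/2\rfloor$.

We have to add $h-g$ handles and $q$ punctures.
Group them in pairs, leaving at most one over.
For two handles, glue $S_0^3$ to three boundary circles of $S_g^b$.
For a handle and a puncture, glue $S_{0,1}^2$ to two circles.
For two punctures, glue $S_{0,2}^1$ to one circle.
For a leftover handle, glue $S_1^1$ to one circle.
A leftover puncture is placed in one of the glued surfaces; if there is none, then $b=r$ and we glue $S_{0,1}^2$ along just one circle.
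The result is $F$.
\end{proof}

\begin{lemma}\label{product}
Let $W\cong S_{k,m}$ be a piece of $F$, and let $H$ be a subgroup of $\Mod(S_k^m)$ that injects into $\Mod(W)$.
Then $H\times\mathbb{Z}^{\rk(F)-\xi(W)}\hookrightarrow\Mod(F)$.
\end{lemma}
\begin{proof}
Extend the elements of $H$ by the identity.
They commute with the Dehn twists about $\partial F$ and about a maximal multicurve disjoint from $W$.
These twists generate a free abelian group of rank $\rk(F)-\xi(W)$ that acts trivially on $W$.
\end{proof}

\begin{proposition}\label{planar}
Under each of the conditions in Theorem \ref{main_3}, $\Mod(S_{0,p}^b)$ is virtually embedded in $\Mod(F)$.
\end{proposition}
\begin{proof}
Put $H=\PMod(S_{0,n})$.
This group has trivial center, and $\PMod(S_{0,n-j}^j)\cong H\times\mathbb{Z}^j$ for $0\leq j\leq n$ by \cite[Theorem 10]{CLM}.

{\bf Case of (1)}.
The surface $F$ has a piece $S_{0,n}$, and Lemma \ref{product} applies.

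{\bf Case of (2)}.
For $m\in\{1,2\}$, we have $B_{2k+m}\hookrightarrow\Mod(S_k^m)$ by \cite{BH}.
If $n=2k+m+1$, this gives a copy of $H$, which meets the central kernel of $\Mod(S_k^m)\to\Mod(S_{k,m})$ trivially.
Apply Lemma \ref{product} to $W=F^\circ$.

{\bf Case of (3)}.
If $n\leq 2h$, then (1) holds.
If $n=2h+1$, then $b\leq 1$, and we argue as in (2) with $W=S_{h-1,2}$.
If $n=2h+2$, then $b=0$, and a torsion-free finite index subgroup of the hyperelliptic subgroup of $\Mod(F)$ is isomorphic to a finite index subgroup of $\Mod(S_{0,n})$.
\end{proof}

\section{Holomorphic maps between Teichm\"uller spaces \label{holo}}

Let $\Mod_3(S)$ be the subgroup of $\PMod(S)$ acting trivially on $H_1(S;\mathbb{Z}/3)$.
We call a subgroup of a mapping class group {\it irreducible} if no curve has a finite orbit under it.
A homomorphism is irreducible if its image is.
We use the following facts from \cite{Iv}.
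\begin{enumerate}
\item[(I1)] $\Mod_3(S)$ is torsion-free, and each of its elements is a multitwist or has a pseudo-Anosov component. If an element preserves a multicurve, then it preserves each of the curves and their sides, and its restriction to each piece is trivial or of infinite order.
\item[(I2)] Suppose $\partial S=\emptyset$. An irreducible subgroup that is not virtually cyclic contains two independent pseudo-Anosov elements, and so does each of its infinite normal subgroups. All these groups have finite centralizers.
\end{enumerate}

\begin{lemma}\label{piece}
Let $S=S_{g,p}^b$ with $\xi(S)\geq 1$, and let $\phi\colon\Gamma\to\Mod(F)$ be a virtual embedding of $\Mod(S)$.
After passing to a finite index subgroup, $\phi(\Gamma)$ preserves a piece $W$ of $F$, and restriction to $W$ induces an irreducible virtual embedding of $\Mod(S^\circ)$ into $\Mod(W)$.
Moreover, $b+\xi(W)\leq\rk(F)$.
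\end{lemma}
\begin{proof}
Take a multicurve in $F$ that is maximal among those whose curves have finite orbits.
We may assume that $\phi(\Gamma)$ preserves it, $\Gamma\leq\Mod_3(S)$ and $\phi(\Gamma)\leq\Mod_3(F)$.
The restrictions $\phi_i\colon\Gamma\to\PMod(W_i)$ to its pieces are irreducible.
The group $K=\bigcap_i\ker\phi_i$ is abelian, since $\phi(K)$ consists of twists about the multicurve and $\partial F$.

Let $Z\cong\mathbb{Z}^b$ be the kernel of $\Gamma\to\Mod(S^\circ)$.
By (I2), if two normal subgroups of $\Gamma$ are not contained in $Z$, then neither is their commutator, and hence neither is their intersection.
Since $[K,K]=1$, we get $\ker\phi_i\leq Z$ for some $i$.
Then $\phi_i(\Gamma)$ is not virtually cyclic, so its central subgroup $\phi_i(Z)$ is trivial by (I1) and (I2).
Put $W=W_i$.
Finally, $\phi(Z)$ and the twists about a pants decomposition of $W$ generate $\mathbb{Z}^{b+\xi(W)}$.
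\end{proof}

The next lemma is a version of an observation of Bridson \cite{Br}.

\begin{lemma}\label{twist}
Let $Y$ have genus at least $2$, let $G\leq\PMod(Y)$ have finite index, and let $t\in G$ be a power of the twist about a boundary circle.
Then every homomorphism $G\to\mathbb{R}$ kills $t$, and every homomorphism $G\to\Mod_3(F)$ sends $t$ to a multitwist.
\end{lemma}
\begin{proof}
The transfer of $\chi\colon G\to\mathbb{R}$ vanishes, because $H_1(\PMod(Y))$ is finite.
Its value on the central element $t$ is $\chi(t)$ times the index.
Hence $\chi(t)=0$.
If the image of $t$ had a pseudo-Anosov component, then $G$ would scale its unstable foliation, and the logarithm of the factor would be a homomorphism not killing $t$.
\end{proof}

\begin{setting}\label{set}
Until the end of Section \ref{cover}, $S=S_{g,p}$ with $g\geq 3$, and $W$ has no boundary.
The group $\Gamma\leq\Mod_3(S)$ is normal and of finite index $N$ in $\PMod(S)$, and $\phi\colon\Gamma\to\Mod_3(W)$ is injective and irreducible.
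\end{setting}

Every curve $\alpha$ of $S$ is adjacent to a piece of genus at least $2$.
By Lemma \ref{twist}, we can write
$$\phi(T_\alpha^N)=\prod_\gamma T_\gamma^{Nw_\gamma(\alpha)}$$
with rational weights $w_\gamma(\alpha)$, where the curves of non-zero weight form a non-empty multicurve $\phi_*(\alpha)$.
Commuting multitwists have non-crossing supports, so $\phi_*(M)=\bigcup_{\alpha\in M}\phi_*(\alpha)$ is a multicurve for every multicurve $M$.

Let $\T(S)$ be the Teichm\"uller space and $\Tb(S)$ its Weil--Petersson completion.
The latter is a CAT(0) space with compact quotient, and it is the union of the strata $\T_M$ of surfaces with nodes exactly at $M$ \cite{Wo}.
The Teichm\"uller metric equals the Kobayashi metric \cite{Ro} and dominates a multiple of the Weil--Petersson metric \cite{Mc}.
In the following theorem, existence comes from \cite{DW, KS}, and the rest is \cite[Theorem 1.2]{DM}.

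\begin{theorem}[Daskalopoulos--Mese]\label{DMthm}
Let $B$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group.
Suppose that the image of $\rho\colon\pi_1(B)\to\Mod(W)$ contains two independent pseudo-Anosov elements.
If there is a $\rho$-equivariant map $\widetilde B\to\Tb(W)$ of finite energy, then there is a harmonic one of finite energy.
It is a smooth pluriharmonic map into a single stratum, and it is holomorphic or antiholomorphic if its real rank is at least $3$ at some point.
\end{theorem}

\begin{proposition}\label{holomap}
After possibly reversing the orientation of $W$, there is a $\phi$-equivariant holomorphic map $u\colon\T(S)\to\T(W)$.
\end{proposition}
\begin{proof}
Give $\T(S)/\Gamma$ McMullen's K\"ahler metric \cite{Mc}, which is complete, has finite volume and is comparable to the Teichm\"uller metric.
We first construct a map of finite energy.

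The $\Gamma$-orbits in $\Tb(S)$ are discrete.
By cocompactness, there are finitely many points $x_i$ and radii $\epsilon_i$ such that the open $\epsilon_i$-balls about the points of $\Gamma x_i$ together cover $\Tb(S)$, and distinct points of $\Gamma x_i$ are at least $4\epsilon_i$ apart.
If $x_i\in\T_M$, choose $y_i\in\T_{\phi_*(M)}$.
By (I1), the stabilizer of $x_i$ consists of multitwists about $M$, and its image fixes $y_i$.
Send $x\in\Tb(S)$ to the barycenter of the points $\phi(f)y_i$ with weights proportional to $\max\{0,\epsilon_i-d(x,fx_i)\}$, where $fx_i$ runs over the orbits.
This map is equivariant and locally Lipschitz.
By cocompactness its local Lipschitz constants are bounded.
They remain bounded for McMullen's metric, so the energy is finite.

Let $u$ be given by (I2) and Theorem \ref{DMthm}.
The stratum containing its image is invariant, so it is $\T(W)$.
Choose $A\cong\mathbb{Z}^3$ in $\Gamma$.
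Since $\phi$ is injective, $u$ induces a homotopy equivalence $\T(S)/A\to\T(W)/\phi(A)$.
Hence it pulls back some closed $3$-form to a non-zero form, and its rank is at least $3$ somewhere.
\end{proof}

We write $t_\alpha$ and $s_\gamma$ for local plumbing parameters of nodes in the source and in the target.

\begin{lemma}\label{extend}
The map $u$ extends continuously to $\Tb(S)\to\Tb(W)$ and sends each $\T_M$ holomorphically into $\T_{\phi_*(M)}$.
All weights are non-negative.
Near a point of $\T_M$, for $\gamma\in\phi_*(M)$ we have
\begin{equation}\label{monomial}
s_\gamma\circ u=(\mbox{\rm a unit})\cdot\prod_{\alpha\in M}t_\alpha^{w_\gamma(\alpha)}.
\end{equation}
\end{lemma}
\begin{proof}
Modulo the twists $T_\alpha^N$ $(\alpha\in M)$, a neighborhood of a point of $\T_M$ is a polydisk $D$ having the $t_\alpha^{1/N}$ among its coordinates \cite{HK}.
Let $D^*=\{\prod t_\alpha\neq 0\}$.
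Then $u$ induces a holomorphic map from $D^*$ to $\T(W)/\Mod_3(W)$.
This manifold is hyperbolically embedded in the compact complex space $\Tb(W)/\Mod_3(W)$, because its Kobayashi distance dominates a multiple of the Weil--Petersson distance.
By the big Picard theorem for hyperbolically embedded spaces \cite[Section 6.3]{Ko}, the map extends holomorphically to $D$.

After shrinking $D$, the connected preimage of $D^*$ is therefore mapped into a small neighborhood of one point $y\in\Tb(W)$.
The stabilizer of $y$ in $\Mod_3(W)$ consists of multitwists about the nodes of $y$.
For each such node $\gamma$, the holomorphic function $s_\gamma\circ u$ vanishes at the origin and nowhere on $D^*$.
So it is a unit times a non-constant monomial.
The monodromy around $t_\alpha=0$ shows that the exponents are the weights, and that the nodes of $y$ are exactly $\phi_*(M)$.
\end{proof}

We also need the following known properties of holomorphic families.
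The first holds because Teichm\"uller space is a bounded domain.
For irreducibility see \cite[Theorem 1.2]{DS}, and for uniqueness see \cite{IS, AAS}.

\begin{theorem}\label{families}
Let $B$ be a connected smooth quasi-projective variety, and let $v\colon\widetilde B\to\T(V)$ be holomorphic and equivariant under $\rho\colon\pi_1(B)\to\PMod(V)$.
If $\rho$ has finite image, then $v$ is constant.
Otherwise $\rho$ is irreducible, and $v$ is the only $\rho$-equivariant holomorphic map.
\end{theorem}

Fix a complete hyperbolic metric of finite area on $W$, and realize curves of $W$ as geodesics.

\begin{definition}
For a piece $Y$ of $S$, let $\partial Y$ be the multicurve adjacent to $Y$.
Let $\Pi_Y\leq\PMod(S)$ be the group of classes supported in $Y$, and put $\Gamma_Y=\Gamma\cap\Pi_Y$.
We define $\Phi(Y)$ to be the union of the components of $W\setminus\phi_*(\partial Y)$ on which $\phi(\Gamma_Y)$ acts non-trivially.
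\end{definition}

\begin{lemma}\label{Phi}
Let $Y$ and $Y'$ be pieces of $S$.
\begin{enumerate}
\item[(1)] If $Y\subset Y'$, then $\Phi(Y)\subset\Phi(Y')$.
\item[(2)] If $Y\cap Y'=\emptyset$, then $\Phi(Y)\cap\Phi(Y')=\emptyset$.
\item[(3)] If $\beta$ is a curve of $Y$, then every curve in $\phi_*(\beta)\setminus\phi_*(\partial Y)$ lies in $\Phi(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be a component of $\Phi(Y)$.
By Lemma \ref{extend}, each slice $\T(Y)\times\{\mathrm{pt}\}$ of $\T_{\partial Y}$ maps holomorphically and $\Gamma_Y$-equivariantly to $\T(V)$.
By (I1) and Theorem \ref{families}, $\Gamma_Y$ acts irreducibly on $V$.
In (1) and (2), the curves of $\phi_*(\partial Y')$ are fixed by $\phi(\Gamma_Y)$ and do not cross $\phi_*(\partial Y)$, so they miss $V$.
This proves (1).

In (2), if $V$ meets a component $V'$ of $\Phi(Y')$, then $V\subset V'$, and $V=V'$ by symmetry.
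We obtain a holomorphic map $\T(Y)\times\T(Y')\to\T(V)$.
By the uniqueness in Theorem \ref{families}, it does not depend on the second variable.
Thus $\Gamma_{Y'}$ fixes a point of $\T(V)$, and so acts trivially on $V$, a contradiction.

Assertion (3) holds because $T_\beta^N\in\Gamma_Y$.
\end{proof}

A function on a subgroup $\Pi\leq\PMod(S)$ that is constant on the cosets of $\Pi\cap\Gamma$ has a well-defined {\it mean}.
Taking means will let us use symmetries of $S$ that do not lie in $\Gamma$.

\begin{lemma}\label{degree}
Let $X$ be a component of $S\setminus M$ containing no puncture of $S$, and let $\gamma\in\phi_*(M)$.
For a curve $\beta$ of $X$, let $\bar w(\beta)$ be the mean of $w_\gamma(f\beta)$ over $f\in\Pi_X$.
\begin{enumerate}
\item[(1)] If $X$ is a one-holed torus bounded by $\zeta$, then $w_\gamma(\zeta)\geq 12\bar w(\beta)$.
\item[(2)] Suppose that $X$ is a four-holed sphere bounded by $\alpha_1,\ldots,\alpha_4$, which need not be distinct. Let $\beta_1,\beta_2,\beta_3$ realize the three partitions of the holes into pairs. Then
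$$\sum_{i=1}^4 w_\gamma(\alpha_i)\geq\sum_{j=1}^3\bar w(\beta_j).$$
If the inequality is strict, then at least one side of $\gamma$ lies in $\Phi(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The means exist because $\phi(\Gamma_X)$ fixes $\gamma$.
Enlarge $M$ until every piece other than $X$ has complexity zero.
The quotient of the closure of $\T_M$ by $\Gamma_X$ is a compact Riemann surface $B$.
It is a branched Galois cover of $\Mb_{1,1}$ or $\Mb_{0,4}$, say of degree $e$.
It carries the tautological family of stable pointed curves, and a second family given by $u$.

If a node $\nu$ persists in one of these families, let $\psi_\nu$ be the sum of the degrees on $B$ of the cotangent lines to its two branches.
The normal bundle of the corresponding branch of the boundary of moduli space is the tensor product of the two tangent lines, so it has degree $-\psi_\nu$ on $B$ \cite{ACG}.
Comparing divisors in \eqref{monomial}, we obtain
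$$\psi_\gamma=\sum_{\alpha\in M}w_\gamma(\alpha)\psi_\alpha-\sum_x w_\gamma(\beta_x)\,\mathrm{ord}_x(t_{\beta_x}),$$
where $x$ runs over the cusps of $B$ and $\beta_x\subset X$ is the curve pinched at $x$.
On $\Mb_{1,1}$, the cotangent line has degree $1/24$ and the boundary has degree $1/2$.
On $\Mb_{0,4}$, each of the four cotangent lines and each of the three boundary points has degree $1$.
Hence $\psi_\gamma/e$ equals $w_\gamma(\zeta)/24-\bar w(\beta)/2$ in (1), and $\sum w_\gamma(\alpha_i)-\sum\bar w(\beta_j)$ in (2).

Cotangent lines are nef on $\Mb_{k,m}$ \cite{ACG}, so $\psi_\gamma\geq 0$.
If neither side of $\gamma$ lies in $\Phi(X)$, then the pointed components adjacent to $\gamma$ form trivial families by Theorem \ref{families}, and $\psi_\gamma=0$.
\end{proof}

\section{Tetrahedral decompositions of surfaces \label{tetra}}

Let $\overline S$ and $\overline W$ be the closed surfaces obtained by filling in the punctures.
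The goal of this section is a non-zero equivariant map $H_1(\overline S)\to H_1(\overline W)$.
The first lemma uses two of Faber's test curves for nef divisors, as in \cite{GKM}.

\begin{lemma}\label{share}
If $\alpha$ and $\beta$ are disjoint curves with connected complement, then $\phi_*(\alpha)$ and $\phi_*(\beta)$ have no common component.
\end{lemma}
\begin{proof}
Fix $\gamma\in\phi_*(\alpha)$ and put $\Sigma=S\setminus\alpha$.
For a curve $\zeta$ of $\Sigma$, let $m(\zeta)$ be the mean of $w_\gamma(f\zeta)$ over $f\in\Pi_\Sigma$.
It takes one value $m_0$ on all non-separating curves of $\Sigma$.

Since $\Sigma$ has genus at least $2$, the curve $\beta$ lies in a two-holed torus whose boundary curves are non-separating in $\Sigma$.
Cutting this torus along $\beta$ gives a four-holed sphere.
One of the three partitions of its holes is realized by a curve $\zeta$ that bounds a one-holed torus containing $\beta$.
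The other two are realized by non-separating curves of $\Sigma$.
Apply Lemma \ref{degree}, with $\alpha\in M$, to all $\Pi_\Sigma$-translates of the one-holed torus and of the four-holed sphere, and take means.
This gives
$$m(\zeta)\geq 12m_0,\qquad 4m_0\geq 2m_0+m(\zeta).$$
Hence $m_0\leq 0$.
Since the weights are non-negative, $w_\gamma(\beta)=0$.
\end{proof}

\begin{definition}
If $k$ disjoint curves divide $S$ into two pieces, each adjacent to all $k$ curves, we call each piece a {\it $k$-block}.
Blocks may have genus and punctures.
A {\it tetrahedral decomposition} is a division of $S$ by six curves $\alpha_{ij}$ $(1\leq i<j\leq 4)$ into four pieces $P_1,\ldots,P_4$, where $\alpha_{ij}$ lies between $P_i$ and $P_j$.
Each $P_i$ is a $3$-block, and each $X_{ij}=P_i\cup\alpha_{ij}\cup P_j$ is a $4$-block.
\end{definition}

Since $g\geq 3$, every $3$-block of genus zero occurs in a tetrahedral decomposition.
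Below, pairs of pants and four-holed spheres contain no puncture of $S$.

\begin{lemma}\label{block}
Let $X$ and $X'$ be complementary $4$-blocks.
Then $W\setminus\phi_*(\partial X)=\Phi(X)\sqcup\Phi(X')$, and every curve of $\phi_*(\partial X)$ has one side in each part.
\end{lemma}
\begin{proof}
Let $\gamma\in\phi_*(\alpha)$ with $\alpha\in\partial X$.
Choose a four-holed sphere $X_0\subset X$ which is a $4$-block adjacent to $\alpha$.
By Lemma \ref{share}, $w_\gamma$ vanishes on every curve of $X_0$ or $\partial X_0$ other than $\alpha$.
By Lemma \ref{degree} (2), one side of $\gamma$ lies in $\Phi(X_0)\subset\Phi(X)$.
In the same way one side lies in $\Phi(X')$, which is disjoint from $\Phi(X)$.
Every component of $W\setminus\phi_*(\partial X)$ is adjacent to some such $\gamma$.
\end{proof}

\begin{lemma}\label{regions}
Given a tetrahedral decomposition, put $R_i=\bigcap_{j\neq i}\Phi(X_{ij})$.
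Then $W\setminus\bigcup\phi_*(\alpha_{ij})=R_1\sqcup\cdots\sqcup R_4$, and every curve of $\phi_*(\alpha_{ij})$ has one side in $R_i$ and the other in $R_j$.
\end{lemma}
\begin{proof}
By Lemma \ref{share}, no two of the six multicurves $\phi_*(\alpha_{ij})$ have a common component.
Let $U$ be a component of their complement.
Say that $U$ {\it selects} the edge $ij$ of the tetrahedron if $U\subset\Phi(X_{ij})$.
By Lemma \ref{block}, $U$ selects exactly one edge from each pair of opposite edges.
Three such edges form either the star of a vertex or a triangle.

If $U$ is adjacent to $\gamma\in\phi_*(\alpha_{ij})$, then $U$ selects $ij$ by Lemma \ref{Phi} (3).
By Lemma \ref{block}, crossing $\gamma$ keeps $ij$ and replaces the other two selected edges by their opposites.
This exchanges the stars of $i$ and $j$, and it takes triangles to triangles.
Since $W$ is connected, it remains to exclude the possibility that every component selects a triangle.

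Suppose that this happens.
The six multicurves are non-empty, so some $U$ is adjacent to two of them.
We may assume that these are $\phi_*(\alpha_{13})$ and $\phi_*(\alpha_{23})$.
Then $U$ selects $12$, and is a component of $\Phi(X_{12})\setminus\phi_*(\alpha_{12})$.
Replace $\alpha_{34}$ by a curve of $X_{34}$ that separates $\alpha_{13},\alpha_{24}$ from $\alpha_{14},\alpha_{23}$.
This produces another tetrahedral decomposition, for which $U$ is still a complementary component.
But now $\alpha_{13}$ and $\alpha_{23}$ correspond to opposite edges, and $U$ selects both, a contradiction.
\end{proof}

For a surface of genus at least $2$, the pure mapping class group is generated by the twists about the following {\it standard curves}: Lickorish's curves, together with further meridians of the last handle that separate the punctures and boundary circles from one another \cite[Section 4.4]{FM}.
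They are non-separating, and any two meet at most once.

Let $\alpha$ be an oriented non-separating curve.
Choose a $4$-block $X$ adjacent to $\alpha$ on the left, and orient each curve of $\phi_*(\alpha)$ so that $\Phi(X)$ is on its left.

\begin{lemma}\label{orient}
This orientation does not depend on $X$.
\end{lemma}
\begin{proof}
Let $P$ be a pair of pants which is a $3$-block, and complete it to a tetrahedral decomposition with $P_1=P$.
We claim that $R_1$ depends only on $P$.
Since $W$ is connected, there is only one way to divide the components of $W\setminus\phi_*(\partial P)$ into two classes so that each curve has a side in each class.
The set $R_1$ is the class that does not contain $\phi_*(\alpha_{34})$.
Any non-separating curve of the complementary block can serve as $\alpha_{34}$, and any two such curves are crossed by a third.
If two curves cross, then their multicurves cross, since $\phi$ is injective; so these multicurves lie in the same class.
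This proves the claim.

If $P$ is adjacent to $\alpha$ on the left, let $o(P)$ be the orientation of $\phi_*(\alpha)$ with $R_1$ on the left.
By Lemma \ref{Phi} (1), we may assume that $X$ is a four-holed sphere.
If $P\subset X$, there is a tetrahedral decomposition with $P=P_1$ and $X=X_{12}$, so $X$ defines the orientation $o(P)$.
It remains to show that $o(P)$ does not depend on $P$.

Cut $S$ along $\alpha$ to get $\Sigma$, and let $\alpha^+$ be the left boundary circle.
The pairs of pants in question are the neighborhoods $P_\delta$ of $\alpha^+\cup\delta$, where $\delta$ is a non-separating arc with both ends on $\alpha^+$.
They form one orbit of $\PMod(\Sigma)$.
Write $\sim$ for the invariant equivalence relation generated by lying in a common four-holed sphere $X$ as above.
It suffices to prove $T_\beta P_\delta\sim P_\delta$ for one $\delta$ and every standard curve $\beta$ of $\Sigma$.

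Take $\delta$ parallel to the meridians of the last handle, so that it meets each $\beta$ at most once.
Suppose that it meets $\beta$.
The complement of $\delta\cup\beta$ is connected and has genus $g-2\geq 1$.
It contains a non-separating arc $\delta'$ with both ends in one component of $\alpha^+\setminus\delta$.
A neighborhood of $\alpha^+\cup\delta\cup\delta'$ is a four-holed sphere with connected complement.
Therefore $P_\delta\sim P_{\delta'}=T_\beta P_{\delta'}\sim T_\beta P_\delta$.
\end{proof}

Let $\tau(\alpha)\in H_1(\overline W;\mathbb{Z})$ be the sum of the oriented curves of $\phi_*(\alpha)$, taken without weights.
Then $\tau$ is $\phi$-equivariant and $\tau(-\alpha)=-\tau(\alpha)$.
If $\alpha,\alpha',\alpha''$ form the oriented boundary of a $3$-block of genus zero, then their multicurves bound a region $R_i$ by Lemma \ref{regions}, and hence
\begin{equation}\label{pants}
\tau(\alpha)+\tau(\alpha')+\tau(\alpha'')=0.
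\end{equation}

\begin{lemma}\label{linear}
There is a homomorphism $L\colon H_1(\overline S;\mathbb{Z})\to H_1(\overline W;\mathbb{Z})$ with $\tau(\alpha)=L[\alpha]$ for every oriented non-separating curve $\alpha$.
\end{lemma}
\begin{proof}
Call $(\alpha,\beta)$ a {\it positive pair} if the curves meet exactly once, with sign $+1$.
Let $\alpha*\beta$ be the oriented resolution of the crossing, and put
$$\Delta(\alpha,\beta)=\tau(\alpha*\beta)-\tau(\alpha)-\tau(\beta).$$
Suppose that $(\alpha',\beta)$ is also positive, and that $\alpha$ and $\alpha'$ are disjoint with connected complement.
A neighborhood of $\alpha$, $\alpha'$ and an arc of $\beta$ between them is a $3$-block whose third boundary curve misses $\beta$.
Apply \eqref{pants} to this block and to its image under the twist about $\beta$ that takes $\alpha$ to $\alpha*\beta$.
We get $\tau(\alpha)-\tau(\alpha')=\tau(\alpha*\beta)-\tau(\alpha'*\beta)$, that is, $\Delta(\alpha,\beta)=\Delta(\alpha',\beta)$.
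The same holds in the second variable.

Now let $(\alpha,\beta)$ and $(\alpha',\beta')$ be positive pairs in disjoint one-holed tori.
Let $\zeta$ be an oriented band sum of $\alpha$ and $\alpha'$ along an arc missing $\beta\cup\beta'$.
Then
$$\Delta(\alpha,\beta)=\Delta(\zeta,\beta)=\Delta(\zeta,\beta')=\Delta(\alpha',\beta').$$
This also applies to $(-\alpha,-\beta)$.
Thus $\Delta(\alpha,\beta)=\Delta(-\alpha,-\beta)=-\Delta(\alpha,\beta)$, and $\Delta=0$.

The standard curves of $S$ can be ordered so that the first $2g$ form a basis of $H_1(\overline S)$, and each later one bounds a $3$-block of genus zero together with two earlier ones.
Define $L$ to agree with $\tau$ on this basis.
By \eqref{pants}, they agree on the set $\mathcal{B}$ of all standard curves.
If they agree on $f\mathcal{B}$, then they agree on $fT_\beta^{\pm1}\mathcal{B}$ for $\beta\in\mathcal{B}$, because $\Delta=0$.
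Hence they agree on $f\mathcal{B}$ for all $f\in\PMod(S)$.
\end{proof}

\begin{lemma}\label{nonzero}
The homomorphism $L$ is not zero.
\end{lemma}
\begin{proof}
Suppose that $\tau=0$.
For each oriented non-separating $\alpha$, there is then a locally constant function $\lambda_\alpha\colon W\setminus\phi_*(\alpha)\to\mathbb{Z}$ that is larger by $1$ on the left of each curve than on the right.
The function $D_\alpha(x,y)=\lambda_\alpha(x)-\lambda_\alpha(y)$ depends only on $\alpha$, and $D_{-\alpha}=-D_\alpha$.
For disjoint $\alpha,\beta$ with connected complement, put
$$I(\alpha,\beta)=\int_{W\times W}D_\alpha D_\beta,$$
using hyperbolic area.
By the Gauss--Bonnet theorem, $I$ is $\Gamma$-invariant.
Some element of $\PMod(S)$ takes $(\alpha,\beta)$ to $(-\alpha,\beta)$.
Hence the mean of $I(f\alpha,f\beta)$ over $f\in\PMod(S)$ is zero.

Take any tetrahedral decomposition.
Let $D_{ij}$ be the function for $\alpha_{ij}$ oriented as part of $\partial P_i$, and put $E=\sum_{i<j}D_{ij}^2$.
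By Lemma \ref{regions},
$$\sum_{j\neq i}D_{ij}(x,y)=1_{R_i}(x)-1_{R_i}(y).$$
Square this and sum over $i$.
The result is at most $2$, and it is zero where $E=0$.
Therefore
$$\sum_{i,j,k\ \mathrm{distinct}}D_{ij}D_{ik}\leq 2\min\{E,1\}-2E\leq 0.$$
The functions $\lambda_{\alpha_{12}}$ and $\lambda_{\alpha_{13}}$ are both non-constant, so there are two points at which both take different values.
Thus $E\geq 2$ on a non-empty open set, and the integral of the left side is negative.
This holds for every tetrahedral decomposition.
However, the mean of the integral over a $\PMod(S)$-orbit of decompositions is zero, a contradiction.
\end{proof}

\section{Coverings of Riemann surfaces \label{cover}}

The image of $\Gamma$ has finite index in $\mathrm{Sp}(2g,\mathbb{Z})$, so $\Gamma$ acts irreducibly on $H^1(\overline S;\mathbb{C})$.
By Poincar\'e duality, $L$ therefore gives an equivariant injection
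$$\iota\colon H^1(\overline S;\mathbb{C})\to H^1(\overline W;\mathbb{C})$$
that commutes with complex conjugation.
It multiplies the cup product by a constant $d$, since the invariant alternating form is unique up to scale.

Fix $x\in\T(S)$.
Let $(C,Z)$ and $(C',Z')$ be the compact Riemann surfaces with marked points represented by $x$ and $u(x)$.
The cotangent spaces $Q$ and $Q'$ at these points consist of the quadratic differentials with at most simple poles at the marked points and no other poles.
The next lemma uses the idea behind Kra's theorem on abelian Teichm\"uller disks \cite{Kr}.

\begin{lemma}\label{abelian}
Let $\omega\neq 0$ be a holomorphic $1$-form on $C$.
Then $\omega'=\iota(\omega)$ is a holomorphic $1$-form on $C'$, and $du$ sends the class of the Beltrami differential $\overline\omega/\omega$ to that of $\overline{\omega'}/\omega'$.
\end{lemma}
\begin{proof}
The map $\iota$ is a flat section of a polarized variation of Hodge structure of weight zero over the quasi-projective variety $\T(S)/\Gamma$.
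By the theorem of the fixed part \cite[Theorem 7.22]{Sc}, its Hodge components are flat, and hence equivariant.
The components of types $(1,-1)$ and $(-1,1)$ have non-zero kernels, so they vanish by irreducibility.
Thus $\iota$ preserves types.

Put $\mu=\overline\omega/\omega$.
Holomorphic maps do not increase the Kobayashi norm, so $du(\mu)$ has a representative $\mu'$ with $\|\mu'\|_\infty\leq 1$.
By the Ahlfors--Rauch formula, $\int\omega^2\mu$ is a universal multiple of the cup product of $\nabla_\mu\omega$ and $\omega$, where $\omega$ is extended to a holomorphic section of the Hodge bundle and $\nabla$ is the Gauss--Manin connection.
Hence
$$\int_{C'}\omega'^2\mu'=d\int_C\omega^2\mu=d\int_C|\omega|^2=\int_{C'}|\omega'|^2.$$
Since $|\mu'|\leq 1$, this forces $\mu'=\overline{\omega'}/\omega'$ almost everywhere.
\end{proof}

We now compare the distributions of ratios of differentials.
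This method comes from Markovi\'c's proof of Royden's theorem \cite{Ma}, which also underlies the work of Benirschke--Serv\'an on isometric embeddings \cite{BS}.
Our map is not assumed to be isometric, so we work only with the directions in Lemma \ref{abelian}.

\begin{lemma}\label{trace}
If $C$ is not hyperelliptic, there is a non-constant holomorphic map $\sigma\colon C'\to C$ whose trace $\sigma_*$ sends $Q'$ into $Q$.
\end{lemma}
\begin{proof}
Choose a basis $\omega_0,\ldots,\omega_{g-1}$ of holomorphic $1$-forms on $C$.
Consider the maps $\kappa=(\omega_i/\omega_0)_{i\geq1}$ and $\kappa'=(\omega_i'/\omega_0')_{i\geq1}$ to $\mathbb{C}^{g-1}$, defined outside finite sets.
Let $\eta'\in Q'$ and $\eta=du^*(\eta')\in Q$.
Then $m=\eta\,\overline{\omega_0}/\omega_0$ and $m'=\eta'\,\overline{\omega_0'}/\omega_0'$ are finite complex measures.

Let $\ell\neq 0$ be a linear form on $\mathbb{C}^{g-1}$, let $t\in\mathbb{C}$, and put $K(z)=\bar z/z$.
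Lemma \ref{abelian} for $\omega=(\ell\circ\kappa-t)\omega_0$ gives
$$\int_C K(\ell\circ\kappa-t)\,dm=\int_{C'}K(\ell\circ\kappa'-t)\,dm'.$$
As a distribution, $\partial_{\bar z}^2K=\partial_{\bar z}(1/z)$ is $\pi$ times the Dirac mass at $0$.
Applying $\partial_{\bar t}^2$, we get $(\ell\circ\kappa)_*m=(\ell\circ\kappa')_*m'$.
As $\ell$ is arbitrary, $\kappa_*m$ and $\kappa'_*m'$ have the same Fourier transform, so
\begin{equation}\label{measure}
\kappa_*m=\kappa'_*m'.
\end{equation}

For $\eta'=\omega_0'^2$, the measure $m'=|\omega_0'|^2$ is positive with full support.
So \eqref{measure} shows that the map $C'\to\mathbb{P}^{g-1}$ defined by the $\omega_i'$ lands in the canonical image of $C$, which is isomorphic to $C$.
This defines $\sigma$.
It is non-constant because the $\omega_i'$ are linearly independent.

There is a meromorphic function $\theta$ with $\omega_i'=\theta\,\sigma^*\omega_i$ for all $i$.
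Over a small generic disk in $C$ with local inverses $\sigma_j$ of $\sigma$, put $\theta_j=\theta\circ\sigma_j$.
Then \eqref{measure} reads
$$\eta=\sum_j(\overline{\theta_j}/\theta_j)\,\sigma_j^*\eta'.$$
For $\eta'=\omega_0'^2$, this says $\eta/\omega_0^2=\sum|\theta_j|^2$.
A real-valued holomorphic function is constant.
Taking the Laplacian, we see that each $\theta_j$ is constant, and so is $\theta$.
Therefore $\sigma_*\eta'=(\theta/\bar\theta)\eta\in Q$ for every $\eta'\in Q'$.
\end{proof}

\begin{lemma}\label{unbranched}
The map $\sigma$ sends $Z'$ and all of its critical points into $Z$.
\end{lemma}
\begin{proof}
Let $y\in C\setminus Z$, and let $z$ be a coordinate at $y$.
The field $\partial_z$ lifts to a meromorphic vector field $v_0$ near $\sigma^{-1}(y)$.
By Lemma \ref{trace}, every $\eta'\in Q'$ satisfies
$$\sum_{y'\in\sigma^{-1}(y)}\mathrm{Res}_{y'}(\eta'v_0)=\mathrm{Res}_y((\sigma_*\eta')\partial_z)=0.$$
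By Serre duality, there is a meromorphic section $v$ of $T_{C'}(-Z')$ that has the same principal parts as $v_0$ along $\sigma^{-1}(y)$ and no other poles.
Then $d\sigma(v)$ is a holomorphic section of $\sigma^*T_C$.
This bundle has negative degree, so $v=0$.
Thus $v_0$ is holomorphic and vanishes at the points of $Z'$ over $y$.
Since $d\sigma(v_0)=\partial_z$ does not vanish, no point over $y$ is critical or lies in $Z'$.
\end{proof}

\begin{theorem}\label{irreducible}
In Setting \ref{set}, $W$ can be identified with a finite cover of $S$, possibly with some punctures filled in, so that $\phi(f)$ is a lift of $f$ for all $f$ in a finite index subgroup.
\end{theorem}
\begin{proof}
Consider the data consisting of a finite cover of $S$, a set of its punctures to be filled in, and an isotopy class of orientation-preserving homeomorphisms from the resulting surface to $W$.
There are countably many such data $j$.
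Each defines a holomorphic map $u_j\colon\T(S)\to\T(W)$ by pulling back complex structures.
By Lemmas \ref{trace} and \ref{unbranched}, the closed analytic sets $\{u=u_j\}$ cover the non-hyperelliptic locus, which is open and non-empty because $g\geq 3$.
By Baire's theorem and the identity theorem, $u=u_j$ for some $j$.

The elements $f\in\Gamma$ having a lift $\tilde f$ that defines a class in $\Mod_3(W)$ form a finite index subgroup.
For these, $\phi(f)u(x)=u(fx)=\tilde fu(x)$.
Since $\Mod_3(W)$ acts freely on $\T(W)$, we have $\phi(f)=\tilde f$.
\end{proof}

\section{Proofs of Theorems \ref{main_1}--\ref{main_4}}

\begin{proof}[Proof of Theorems \ref{main_4} and \ref{main_1}]
By Lemma \ref{piece}, restriction to a piece $W$ gives an irreducible virtual embedding of $\Mod(S^\circ)$.
On a finite index subgroup it is as in Setting \ref{set}, so Theorem \ref{irreducible} applies.
If $S$ is closed, then $W$ is closed, and hence $W=F$.
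This proves Theorem \ref{main_4}.
The finite covers of $S_g$ are exactly the closed surfaces of genus $h\geq 2$ such that $g-1$ divides $h-1$.
Together with Proposition \ref{lift}, this proves Theorem \ref{main_1}.
\end{proof}

For the next two proofs, we recall some facts on the classes $\psi_i\in H^2(\PMod(S_{k,m});\mathbb{Q})$ of the cotangent lines at the punctures.
They vanish if $k\leq 1$ \cite{ACG}.
If $k\geq 2$, then $\psi_i^k=0$ \cite{Io}, while $\psi_1^{k-1},\ldots,\psi_m^{k-1}$ are linearly independent \cite{BSZ}.
For a multicurve $M$ in $F$, let $G_M\leq\PMod(F)$ be the group preserving each curve of $M$ and its sides.
There is a central extension
\begin{equation}\label{central}
1\to\mathbb{Z}^{M\cup\partial F}\to G_M\to\prod_V\PMod(V)\to 1,
\end{equation}
where $V$ runs over the pieces.
The component of its class at a circle $\gamma$ is, up to sign, the sum of the $\psi$-classes of the ends adjacent to $\gamma$.

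\begin{proof}[Proof of Theorem \ref{main_2}]
The ``if part" is Proposition \ref{glue}.
Conversely, let $\phi\colon\Gamma\to\Mod_3(F)$ be a virtual embedding.
The second inequality says $\rk(S_g^b)\leq\rk(F)$, so it holds.
The inequality $g\leq h$ holds by assumption if $g\leq 1$.

{\bf Case of $g\geq 3$}.
By Theorem \ref{main_4}, $F$ has a piece of genus at least $g$.

{\bf Case of $g=2$}.
Let $t\in\Gamma$ be a non-trivial power of a boundary twist.
By Lemma \ref{twist}, $\phi(t)$ is a non-trivial element of $\mathbb{Z}^{M\cup\partial F}$, where $M$ is its non-peripheral support.
Since $t$ is central, $\phi(\Gamma)\leq G_M$.
If $h\leq 1$, the rational class of \eqref{central} vanishes.
So some homomorphism $G_M\to\mathbb{R}$ does not kill $\phi(t)$, contrary to Lemma \ref{twist}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
Let $\phi\colon\Gamma\to\Mod_3(F)$ be a virtual embedding, with $\Gamma$ and $W$ as in Theorem \ref{main_4}.
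A cover of degree at least $2$ has genus at least $2g-1$, so the degree is $1$.
The action on $W$ is faithful by Lemma \ref{piece}, so no puncture is filled in.
Thus $W=S_{g,p}$ with its standard action.

Suppose that the $i$-th end of $W$ is not a puncture of $F$.
Then it is adjacent to a circle $\gamma$ of $\partial W\cup\partial F$.
For $M=\partial W$, the class of \eqref{central} pulls back to zero on $\Gamma$.
Hence $\psi_i=\pm\psi'$ in $H^2(\Gamma;\mathbb{Q})$, where $\psi'$ is the class of the other side of $\gamma$, or zero if $\gamma\subset\partial F$.
If the other side lies in another piece, that piece has genus at most $g-2$, and $\psi'^{\,g-1}=0$.
If it lies in $W$, then $\psi'=\pm\psi_j$ for some $j\neq i$.
Rational cohomology injects under restriction to $\Gamma$, so every case contradicts the linear independence of $\psi_1^{g-1},\ldots,\psi_p^{g-1}$.
Therefore $F=W$.
\end{proof}

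For genus zero we use the following consequence of \cite[Theorem 4.7 and Lemma 5.1]{KK}, applied to the right-angled Artin group on the complement of an $n$-cycle.
The case $n=4$ is trivial.

\begin{theorem}[Katayama--Kuno]\label{KKthm}
Suppose that $n\geq 4$, $n>2k+m$, and $\Mod(S_{0,n})$ is virtually embedded in $\Mod(S_{k,m})$.
Then either $m=0$ and $n\leq 2k+2$, or $m\in\{1,2\}$ and $n=2k+m+1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main_3}]
The ``if part" is Proposition \ref{planar}.
Suppose that there is a virtual embedding and that (1) fails.
Comparing ranks gives $p+2b\leq 3h+q+2r$, so $n>2h+q+r$.
Let $W\cong S_{k,m}$ be given by Lemma \ref{piece}.
Euler characteristics give $2k+m\leq 2h+q+r$, so Theorem \ref{KKthm} applies.

{\bf Case of $W=F^\circ$}.
We have $b\leq\rk(F)-\xi(W)=r$.
Hence (3) holds if $m=0$, and (2) holds otherwise.

{\bf Case of $W\neq F^\circ$}.
Here $m\in\{1,2\}$ and $n=2k+m+1$, so $W$ and $F$ have the same Euler characteristic.
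Thus $F$ is obtained by gluing the two ends of $W$ together.
It follows that $F$ is closed, $n=2h+1$ and $b\leq\rk(F)-\xi(W)=1$.
Hence (3) holds.
\end{proof}

\end{document}
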